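\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\oS}{\overline{S}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
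\numberwithin{equation}{section}

\title[Homology of the Torelli group in degree $g-1$]{Finite generation of the homology of the genus~$g$ Torelli group in degree~$g-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\I_g$ be the Torelli group of a closed oriented surface of genus~$g$. We prove that $H_{g-1}(\I_g;\Z)$ is finitely generated for every $g\ge3$. Finite generation was previously known in degrees at most $g-2$, and in degree $g-1$ only for $g=3$. The proof is uniform in the genus and gives a short new proof of the genus~$3$ case. Its main new ingredient is the use of a Heisenberg subgroup of $\Sp_{2g}(\Z)$ to choose coefficients for which the stabilizers of multicurves have no cohomology in low degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus~$g$, and put $H=H_1(\Sigma_g;\Z)$. The \textit{Torelli group}~$\I_g$ is the kernel of the action of the mapping class group $\Mod(\Sigma_g)$ on~$H$. The quotient by it is $\Sp(H)\cong\Sp_{2g}(\Z)$, which therefore acts on the homology of~$\I_g$.

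Mess~\cite{Mes} showed that $\I_2$ is free of infinite rank, and Johnson~\cite{Joh} showed that $\I_g$ is finitely generated for $g\ge3$. It is an old problem to decide which of the groups $H_k(\I_g;\Z)$ are finitely generated, see \cite[Problem~2.9]{Kir}. They vanish for $k>3g-5$ and are infinitely generated for $2g-3\le k\le 3g-5$, by work of Bestvina, Bux, and Margalit~\cite{BBM} and Gaifullin~\cite{Gai18}.

The first case below this range is $H_2(\I_3;\Z)$. In~\cite{Gai20} Gaifullin studied it through the action of~$\I_3$ on the complex of cycles and found evidence that it is infinitely generated. Later developments went the other way. Minahan and Putman~\cite{MP} proved that $H_2(\I_g;\Q)$ is finite-dimensional for $g\ge5$. Gaifullin~\cite{Gai26a} then proved the folk conjecture that $H_k(\I_g;\Z)$ is finitely generated for $k\le g-2$. Finally, by long spectral sequence computations particular to genus~$3$, he proved that $H_2(\I_3;\Z)$ is finitely generated as well~\cite{Gai26b}. We show that the last result is the first case of a theorem that holds in every genus.

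\begin{theorem}\label{thm_main}
If $g\ge3$ and $k\le g-1$, then $H_k(\I_g;\Z)$ is finitely generated.
\end{theorem}

The case $k=g-1$ is new for all $g\ge4$. So the bound $g-2$ is not optimal in any genus $g\ge3$.

\begin{cor}\label{cor_main}
Theorem~\ref{thm_main} also holds for the Torelli groups of a genus~$g$ surface with one puncture or one boundary component. Moreover, $H_g(\I_g;\Z)$ is a finitely generated $\Z[\Sp(H)]$-module for all $g\ge3$.
\end{cor}

Theorem~\ref{thm_main} is sharp for $g=3$. For $g=4$ it leaves only $H_4(\I_4;\Z)$ undecided. We do not solve the whole problem: the degrees $g\le k\le2g-4$ remain open.

For $x\in H$, let $t_x$ be the transvection $y\mapsto y+(y\cdot x)x$. Following the strategy of~\cite{Gai26a}, we deduce Theorem~\ref{thm_main} from Tavgen's theorem on bounded generation of~$\Sp(H)$ and a statement about transvections.

\begin{theorem}\label{thm_lf}
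Suppose that $g\ge3$, $k\le g-1$, and $\F$ is a field. Then, for each $x\in H$, every element of $H_k(\I_g;\F)$ is annihilated by a nonzero polynomial in~$t_x$.
\end{theorem}

In degrees $k\le g-2$ such a statement follows from Minahan's theorem~\cite{Min} that the complex of curves in the homology class~$x$ is $(g-3)$-acyclic, see~\cite{Gai26a}. That complex has dimension $g-2$, and the argument gives nothing in the next degree. We use Minahan's theorem only for surfaces of smaller genus, and we do not use the results of~\cite{Gai20} or~\cite{Gai26b}.

Let us indicate the other sources of our ideas. The algebraic step in Section~\ref{sec_module} is an elementary form of Bernstein's inequality for quantum tori, cf.~\cite{BG}. Complexes of splitting curves were studied by Minahan~\cite{Min}; we include a proof of the estimate that we need. Our filtrations are versions of the usual bad simplex argument, see~\cite{HV}. A twisted intersection pairing like the one in Lemma~\ref{lem_push} is also used in~\cite{MP}.

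\section{Scheme of the proof of Theorem~\ref{thm_main}}\label{sec_scheme}

Fix $g\ge3$ and a field~$\F$, and write $\Sigma=\Sigma_g$ and $\I=\I_g$. Homology has coefficients in~$\F$ unless stated otherwise. Since $t_{mx}=t_x^{m^2}$, we may assume that $x$ is primitive. Put $t=t_x$ and, for $u\in x^\perp$,
$$
n_u=t_{x+u}t_x^{-1}t_u^{-1}\colon\ y\longmapsto y+(y\cdot x)u+(y\cdot u)x.
$$
Then
\begin{equation}\label{eq_heis}
n_un_v=n_{u+v}\,t^{\,v\cdot u},\qquad n_x=t^2.
\end{equation}
So $t$ and the elements~$n_u$ generate a Heisenberg group~$U$ with centre~$\langle t\rangle$. Let $G$ be its preimage in $\Mod(\Sigma)$.

Assume that Theorem~\ref{thm_lf} fails in a degree $k\le g-1$. We construct a $U$-module~$E$ with $H^k(G;E)\ne0$ and an isotropic subgroup $B\ni x$ with the following property: for $u\in x^\perp\setminus B$, all nonzero polynomials in~$t$ and~$n_u$ are invertible on~$E$. For a curve of class $u\in x^\perp$, let $G_u$ be its stabilizer, and let $E_u$ be obtained from~$E$ by inverting all $n_u^m-1$. Three statements then give a contradiction.
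\begin{enumerate}
\item[(P1)] The map from $H^k(G;E)$ to the product of the groups $H^k(G_u;E_u)$ is injective.
\item[(P2)] If $u\notin B$ or $u=\pm x$, then $H^k(G_u;E_u)=0$. Also the degree~$k$ equivariant cohomology of the complex of curves with classes in $x^\perp\setminus B$ vanishes.
\item[(P3)] For every other curve, the map $H^k(G;E)\to H^k(G_u;E_u)$ is zero.
\end{enumerate}
The extra degree comes from one observation. Cutting $\Sigma$ along a curve lowers the genus by one, which costs one degree in Minahan's theorem. It also creates two holes, and when $n_u-1$ is invertible, pushing these holes around the surface gains two degrees.

Section~\ref{sec_prelim} collects known facts. Sections~\ref{sec_orth} and~\ref{sec_split} contain the acyclicity results, and Section~\ref{sec_stab} treats the stabilizers of multicurves. The module~$E$ is constructed in Section~\ref{sec_module}. The theorems are proved in Sections~\ref{sec_lf} and~\ref{sec_fg}.

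\section{Preliminaries}\label{sec_prelim}

\subsection{Acyclicity}
For a complex~$X$, let $\tC(X)$ be its augmented chain complex, graded so that the empty cell has degree~$0$. Thus a simplex~$\sigma$ has degree~$|\sigma|$, its number of vertices. Write $\sH_*(X)$ for the homology of~$\tC(X)$ and $\sH_*(X,X')$ for that of $\tC(X)/\tC(X')$. Let $\alpha(X)$ and $\alpha(X,X')$ be the lowest degrees in which they are nonzero, or~$\infty$ if there is none. So $\alpha(\varnothing)=0$, the inequality $\alpha(X)\ge d$ means that $X$ is $(d-2)$-acyclic, and $\alpha$ is additive under joins. We have
\begin{equation}\label{eq_les}
\alpha(X)\ge\min\{\alpha(X'),\alpha(X,X')\},\qquad
\alpha(X')\ge\min\{\alpha(X),\alpha(X,X')-1\}.
\end{equation}
If $X'$ is a full subcomplex, then filtering by the number of vertices outside~$X'$ gives
\begin{equation}\label{eq_bad}
\alpha(X,X')\ge\min_\sigma\bigl(|\sigma|+\alpha(X'\cap\lk\sigma)\bigr),
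\end{equation}
where $\sigma$ runs over the nonempty simplices having no vertex in~$X'$.

\subsection{Complexes of curves and arcs}
Surfaces are compact, connected, and oriented. We call boundary components \textit{holes} and denote by~$\oS$ the result of capping all holes of~$S$. Curves are essential, non-peripheral, and taken up to isotopy. Cutting~$S$ along a multicurve produces its \textit{pieces}. If $S$ has genus~$h$ and a multicurve~$\sigma$ has $p$ pieces of genera~$h_i$, then
\begin{equation}\label{eq_genus}
|\sigma|+\textstyle\sum_i h_i=h+p-1.
\end{equation}

\begin{fact}[Harer~\cite{Har}; see also~\cite{Wah}]\label{fact_harer}
Let $S$ have genus~$h$.

\textnormal{(a)} The complex of multicurves with connected complement has $\alpha\ge h$.

\textnormal{(b)} Choose two points of~$\partial S$, and let $r\in\{1,2\}$ be the number of holes containing them. The complex of systems of disjoint arcs joining these points and having connected complement has $\alpha\ge2h+r-1$.
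\end{fact}

\begin{fact}[see~\cite{KLS}]\label{fact_cap}
Let $S_0$ be obtained from~$S$ by capping a hole, and let $X$ be a subcomplex of the curve complex of~$S_0$. Consider the multicurves in~$S$ all of whose components become vertices of~$X$ and whose image is a simplex of~$X$. The complex formed by them maps to~$X$ by a homotopy equivalence.
\end{fact}

Indeed, the fibres of this map are trees, or points if $S_0$ is a closed torus.

For the next two facts, let $S$ be closed of genus $h\ge2$ and let $v\in H_1(S;\Z)$ be primitive. The \textit{complex of cycles} consists of the positively weighted oriented multicurves that represent~$v$ and have no nonempty set of components with zero total class. Its cells correspond to the underlying oriented multicurves.

\begin{fact}[{\cite[Theorem~E]{BBM}}]\label{fact_bbm}
The complex of cycles is contractible.
\end{fact}

\begin{fact}[Minahan~\cite{Min}]\label{fact_min}
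The complex $\CC_v(S)$ of curves in the class~$\pm v$ has $\alpha\ge h-1$.
\end{fact}

\subsection{Equivariant homology}
Let a group~$\Gamma$ act on~$X$, and let $M$ be a $\Gamma$-module. We write $H_*^\Gamma(\pt,X;M)$ for the hyperhomology of~$\Gamma$ with coefficients in $\tC(X)\otimes M$, and use similar notation for cohomology. There is an exact sequence
\begin{equation}\label{eq_pair}
\cdots\to H_q^\Gamma(X;M)\to H_q(\Gamma;M)\to H_q^\Gamma(\pt,X;M)\to\cdots
\end{equation}
and a spectral sequence $H_p(\Gamma;\sH_s(X)\otimes M)\Rightarrow H^\Gamma_{p+s}(\pt,X;M)$. So if $\alpha(X)\ge d$, then $H_q^\Gamma(\pt,X;M)$ vanishes for $q<d$ and equals the coinvariants of $\sH_d(X)\otimes M$ for $q=d$. Recall also that $H_*(\Gamma;M)=0$ if $z-1$ is invertible on~$M$ for some central $z\in\Gamma$.

\begin{lem}\label{lem_ext}
Let $\Gamma'\triangleleft\Gamma$, let $E$ be a $\Gamma/\Gamma'$-module, and let $\CS$ be a multiplicative set of central elements of $\F[\Gamma/\Gamma']$ that are invertible on~$E$. If $\CS^{-1}H_q^{\Gamma'}(\pt,X)=0$ for $q\le d$, then $H^q_\Gamma(\pt,X;E)=0$ for $q\le d$.
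\end{lem}

\begin{proof}
There is a spectral sequence from the groups $\Ext^p_{\Gamma/\Gamma'}\bigl(H_q^{\Gamma'}(\pt,X),E\bigr)$ to the cohomology in question. These groups are unchanged by localizing at~$\CS$.
\end{proof}

For $X=\varnothing$ this is a statement about the homology and cohomology of groups.

\section{Complexes of curves orthogonal to a homology class}\label{sec_orth}

In this section $S$ is a surface of genus~$h$, equipped with a class $x\in H_1(\oS;\Q)$, possibly zero, and a subspace $A\subseteq H_1(S;\Q)$. A curve is \textit{admissible} if it is nonseparating, it is orthogonal to~$x$, and its class is not in~$A$. Let $\CF(S,x,A)$ be the complex of multicurves with admissible components. Let $\CN(S,x,A)$ be the subcomplex of those with connected complement. When $A=0$ the last condition of admissibility is vacuous, and we omit~$A$.

A piece~$S'$ of a multicurve orthogonal to~$x$ inherits such data. The class~$x'$ is dual to the restriction of the form $y\mapsto y\cdot x$, and $A'$ is the preimage of~$A$. We write $\CF(S')$ and $\CN(S')$ for the resulting complexes. By Fact~\ref{fact_cap}, capping a hole does not change the homotopy type of~$\CF$, provided that the class of the hole lies in~$A$ or that the condition on~$A$ is vacuous. We also use the following consequence of duality:
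\begin{itemize}
\item[$(*)$] on a closed surface, a class orthogonal to all curves disjoint from a multicurve~$\sigma$ lies in the span of~$\sigma$.
\end{itemize}

\begin{propos}\label{prop_conn}
Put $\CF=\CF(S,x,A)$ and $\CN=\CN(S,x,A)$.

\textnormal{(a)} If $S$ is closed and $x\notin A$, then $\CF$ is acyclic.

\textnormal{(b)} We always have $\alpha(\CF,\CN)\ge h+1$.

\textnormal{(c)} If the class of some hole is not in~$A$, then $\alpha(\CF)\ge h$ and $\alpha(\CN)\ge h$.

\textnormal{(d)} If $S$ is closed, $x=0$, and $A$ is isotropic, then $\alpha(\CF)\ge h$.
\end{propos}

\begin{proof}[Proof of \textnormal{(a)}]
We use induction on~$h$. For $h=1$ the complex is a point, so let $h\ge2$. Rescale $x$ to be primitive.

First let $A=0$. Let $\mathcal{D}$ be the poset of simplices of~$\CF$ whose span contains~$x$. Forgetting orientations maps the face poset of the complex of cycles to~$\mathcal{D}$. For $\sigma\in\mathcal{D}$, consider the affine space of real weights $w$ on~$\sigma$ with $\sum w_\gamma[\gamma]=x$, divided into faces by the hyperplanes $w_\gamma=0$. The relations among the classes~$[\gamma]$ are the coboundaries on the dual graph of~$\sigma$. Hence a face is unbounded exactly when some nonempty set of its components, oriented by the signs of the weights, has zero total class. So the cycles supported in~$\sigma$ form the bounded complex of an essential hyperplane arrangement, which is contractible \cite[Theorem~4.5.7]{OM}. By Quillen's fibre lemma and Fact~\ref{fact_bbm}, $\mathcal{D}$ is contractible.

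Now let $\sigma\notin\mathcal{D}$. We claim that $\lk\sigma$ is acyclic. The curves that are nonseparating in their pieces span a full subcomplex of it. Let $\tau$ be a possibly empty simplex of $\lk\sigma$ formed by other curves. The part of that subcomplex disjoint from~$\tau$ is the join of the complexes $\CF(S')$ over the pieces of $\sigma\cup\tau$. The span of $\sigma\cup\tau$ equals that of~$\sigma$. So by~$(*)$ some piece has $x'\ne0$, and the join is acyclic by induction. The claim follows from~\eqref{eq_bad}. Delete the simplices outside~$\mathcal{D}$ from the face poset of~$\CF$, in order of increasing size. At the moment of deletion the link of~$\sigma$ is $\lk\sigma$, so homology does not change. Thus $\CF$ is acyclic.

For general~$A$, apply~\eqref{eq_bad} to $\CF\subseteq\CF(S,x)$. Let $\sigma$ be a simplex with all classes in~$A$. A curve separating a piece of~$\sigma$ has its class in~$A$. Hence $\CF\cap\lk\sigma$ is the join of the complexes $\CF(S')$, and we may cap all holes of each piece. Suppose that every $x'$ were the image of a class $a'\in A'$. Then $x-\sum a'$ would lie in the span of~$\sigma$ by~$(*)$, so that $x\in A$. Therefore some factor of the join is acyclic by induction.
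\end{proof}

\begin{proof}[Proof of \textnormal{(b)} and \textnormal{(c)}]
We prove both statements by induction on~$h$, the case $h=0$ being trivial.

For a simplex of~$\CF$, let $\sigma$ be the set of its curves that are adjacent to two different pieces. The simplex lies in~$\CN$ exactly when $\sigma$ is empty. Filter $\tC(\CF)/\tC(\CN)$ by~$|\sigma|$. The summand for~$\sigma$ is the chain complex of the join of the $\CN(S')$ over the $p\ge2$ pieces of~$\sigma$, shifted by~$|\sigma|$. Each piece has genus less than~$h$ and has a hole with class outside~$A$. By induction and~\eqref{eq_genus}, the summand has no homology below degree $h+p-1$. This proves~(b).

We next note that
\begin{equation}\label{eq_free}
\alpha\bigl(\CN(S,x)\bigr)\ge h.
\end{equation}
For $x=0$ this is Fact~\ref{fact_harer}(a). For $x\ne0$ the complex $\CF(S,x)$ is acyclic by~(a), and we apply~(b).

Now let $y$ be a hole with $[y]\notin A$. Let $X\subseteq\CF(S,x)$ consist of the simplices in which the curves with classes in~$A$ have connected complement. Then $X$ contains $\CN(S,x)$, and $\CF$ is a full subcomplex of~$X$. Let $\sigma$ be a nonempty simplex of~$X$ with all classes in~$A$. It has one piece~$S'$, of genus $h'=h-|\sigma|$. Put $L=\CF\cap\lk\sigma$. We claim that $\alpha(L)\ge h'+1$.

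The complex~$L$ contains $\CF(S')$ as a full subcomplex, and $\alpha(\CF(S'))\ge h'$ by induction. The other vertices of~$L$ separate~$S'$. A simplex formed by them cuts~$S'$ into pieces of total genus~$h'$, each having a hole with class outside~$A$. So $\alpha(L,\CF(S'))\ge h'+1$ by~\eqref{eq_bad} and induction. It remains to see that the inclusion $\CF(S')\to L$ is null-homotopic.

Let $z$ be a hole of~$S'$ coming from~$\sigma$. Choose a curve~$c$ that bounds a pair of pants together with $y$ and~$z$, and let $S''$ be the rest of~$S'$. The curve $c$ is not peripheral in~$S'$, since otherwise $y$ would be null-homologous in~$S$. It is parallel to~$z$ in~$\oS$, and its class is $\pm([y]+[z])\notin A$. Hence $c$ is a vertex of~$L$. Since $[z]\in A$, capping~$z$ gives a homotopy equivalence that is left inverse to the inclusion $\CF(S'')\to\CF(S')$. As $\CF(S'')$ lies in the star of~$c$, the claim follows.

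By~\eqref{eq_bad} we get $\alpha(X,\CF)\ge h+1$. With~(b) this gives $\alpha(X,\CN)\ge h+1$. So $\sH_q(\CN)\to\sH_q(X)$ is injective for $q<h$. This map factors through $\sH_q(\CN(S,x))$, which vanishes by~\eqref{eq_free}. Hence $\alpha(\CN)\ge h$, and $\alpha(\CF)\ge h$ by~(b).
\end{proof}

\begin{proof}[Proof of \textnormal{(d)}]
Again we use induction on~$h$. Put $\CF_0=\CF(S,0)$. By Fact~\ref{fact_harer}(a) and~(b) above, $\alpha(\CF_0)\ge h$. Filter $\tC(\CF_0)/\tC(\CF)$ by the number of curves with classes in~$A$. As in~(a), the summand for a simplex~$\sigma$ of such curves comes from the join of the $\CF(S')$, and all holes may be capped. By induction it has no homology below degree $h+p-1$, where $p$ is the number of pieces of~$\sigma$. So $\alpha(\CF_0,\CF)\ge h$, and it suffices to prove that $\sH_h(\CF_0)\to\sH_h(\CF_0,\CF)$ is onto.

The top filtration term of a relative cycle of degree~$h$ is homologous to a sum of terms $\sigma*\xi$. Here $\sigma=\{a_1,\dots,a_j\}$ has one piece~$S'$, and $\xi$ is a cycle of $\CF(S')$. Choose disjoint one-holed tori in which $a_i$ meets a curve~$b_i$ once, and let $S''$ be their complement. The complexes $\CF(S'')$ and $\CF(S')$ are both equivalent, by capping, to the complex of the same closed surface. So we may take $\xi$ in $\CF(S'')$. Since $A$ is isotropic, $[b_i]\notin A$. Therefore
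$$
(a_1-b_1)*\dots*(a_j-b_j)*\xi
$$
is a cycle of~$\CF_0$ with top term $\sigma*\xi$. Subtracting such cycles lowers the filtration, and surjectivity follows.
\end{proof}

Parts (a) and~(b) together give the following.

\begin{cor}\label{cor_conn}
If $S$ is closed and $x\notin A$, then $\alpha(\CN(S,x,A))\ge h$.
\end{cor}

\section{Complexes of splitting curves}\label{sec_split}

Suppose that the holes of a genus~$h$ surface~$S$ are divided into nonempty sets $D_+$ and~$D_-$. Let $Y(S)$ be the complex of curves separating $D_+$ from~$D_-$. The curves in any simplex are linearly ordered from $D_+$ to~$D_-$. Put $\epsilon_\pm=1$ if $|D_\pm|\ge2$, and $\epsilon_\pm=0$ otherwise.

\begin{propos}\label{prop_split}
We have $\alpha(Y(S))\ge h-1+\epsilon_++\epsilon_-$.
\end{propos}

\begin{proof}
Denote the right-hand side by~$d$, and use induction on $2h+|D_+|$. Choose two points on holes in~$D_+$, on different holes if possible. Let $X_0$ be the arc complex of Fact~\ref{fact_harer}(b), so that $\alpha(X_0)\ge2h+\epsilon_+\ge d$. Let $X$ be the complex whose simplices are unions of a simplex of~$X_0$ and a simplex of~$Y(S)$ disjoint from it.

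Filter $\tC(X)/\tC(X_0)$ by the complexity of the part of~$S$ beyond the first curve~$\gamma$ of a simplex. Suppose that the side of~$\gamma$ containing~$D_+$ has genus~$h_0$. The summand for~$\gamma$ is the chain complex, shifted by~$1$, of the join of the arc complex of that side and the splitting complex of the other side. It has no homology below degree
$$
1+(2h_0+\epsilon_+)+(h-h_0-1+\epsilon_-)\ge d.
$$
Hence $\alpha(X)\ge d$.

By \eqref{eq_les} and~\eqref{eq_bad}, it remains to show that $j+\alpha(L)\ge d+1$, where $L$ is the part of $Y(S)$ disjoint from a system of $j\ge1$ arcs. Cut along the arcs. We get a surface~$S'$ of genus $h'\ge h-j+\epsilon_+$ in which $D_+$ is replaced by a set~$D_+'$, and $2h'+|D_+'|=2h+|D_+|-j$. If $|D'_+|\ge2$, then $L=Y(S')$, and induction gives $j+\alpha(L)\ge j+h'+\epsilon_-\ge d+1$. If $D_+'$ is a single hole, then $L$ is a cone on the curve parallel to that hole, unless $S'$ is an annulus. In the last case $\epsilon_-=0$ and $j=2h+|D_+|-1\ge d+1$.
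\end{proof}

\section{Stabilizers of multicurves}\label{sec_stab}

We return to the notation of Section~\ref{sec_scheme}. Let $\sigma$ be a simplex of $\CN(\Sigma,x)$, with classes $u_1,\dots,u_j$ spanning a direct summand~$W$ of~$H$. Let $S$ be its piece, of genus $h=g-j$. Denote by $\Gamma_\sigma$ the group of mapping classes fixing each curve of~$\sigma$ with its orientation, and put $\I_\sigma=\I\cap\Gamma_\sigma$.

\subsection{Pushing two holes}
Choose a curve of~$\sigma$, with class~$u$, and let $S^\circ$ be obtained from~$S$ by capping its two holes. Let $\Pi\triangleleft\Gamma_\sigma$ be generated by the twists about the curves of~$\sigma$ and the mapping classes that push these two holes around~$S^\circ$.

Suppose that $h\ge2$. By the Birman exact sequence, the quotient of~$\Pi$ by these twists is $P=\pi_1\Conf_2(S^\circ)$. Modulo the twists, a braid whose strands have classes $y_1,y_2$ acts on~$H$ by $y\mapsto y+(y\cdot u)y'+(y\cdot y')u$, where $y'=\pm(y_1-y_2)$. Hence $P'=\Pi\cap\I$ is isomorphic to the kernel of the surjection
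$$
P\longrightarrow W^\perp/\langle u\rangle,\qquad (y_1,y_2)\longmapsto y_1-y_2.
$$
Since $x\in W^\perp$, the element $n_u$ lifts to some $\nu\in\Pi$.

\begin{lem}\label{lem_push}
Let $h\ge2$. Suppose that $\I_\sigma\Pi$ acts on a complex~$X$ and that $\Pi$ acts trivially on~$\sH_*(X)$. Then $H_q^{\I_\sigma}(\pt,X)$ is annihilated by a power of $n_u-1$ for $q\le\alpha(X)+1$.
\end{lem}

\begin{proof}
Let $\rho$ be a nontrivial character of $H_1(S^\circ;\Z)$ with values in an extension field of~$\F$. We claim that $H_0$ and~$H_1$ of $\Conf_2(S^\circ)$ with coefficients in $\rho\boxtimes\rho^{-1}$ vanish. They vanish for $S^\circ\times S^\circ$ by the K\"unneth formula. The local system is trivial on the diagonal, which has codimension~$2$. So the claim reduces to the nonvanishing of the intersection pairing between $H_1(S^\circ;\rho)$ and $H_1(S^\circ;\rho^{-1})$. If $S^\circ$ has $m$ holes, then $\dim H_1(S^\circ;\rho)=2h-2+m$. The radical of the pairing comes from the boundary and has dimension at most~$m$. Since $h\ge2$, the claim follows.

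By Nakayama's lemma, $H_0(P')$ and $H_1(P')$ are supported at the trivial character as finitely generated modules over $\F[W^\perp/\langle u\rangle]$. So a power of $\nu-1$ annihilates them. The element $\nu$ centralizes $\I_\sigma/P'$, because $[\nu,\I_\sigma]\subseteq\Pi\cap\I$. By the Hochschild--Serre spectral sequence, $H_q^{\I_\sigma}(\pt,X)$ has a finite filtration by subquotients of the groups
$$
H_a\bigl(\I_\sigma/P';H_b(P')\otimes\sH_s(X)\bigr),\qquad a+b+s=q,\quad s\ge\alpha(X).
$$
For $q\le\alpha(X)+1$ we have $b\le1$, and the lemma follows.
\end{proof}

\subsection{Vanishing of localized homology}
Let $\CS_\sigma$ be the multiplicative set generated by the elements $t^m-1$ and $n_{u_i}^m-1$, where $m\ge1$. If $j=1$ and $u_1\ne\pm x$, let $\CS_\sigma^+$ be the larger set generated by all $t^an_{u_1}^b-1$ with $(a,b)\ne(0,0)$. In all other cases put $\CS_\sigma^+=\CS_\sigma$.

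\begin{propos}\label{prop_stab}
We have $(\CS_\sigma^+)^{-1}H_q(\I_\sigma)=0$ for $q\le h$.
\end{propos}

\begin{proof}
Let $V$ be the smallest direct summand of~$H$ containing $W$ and~$x$. It is isotropic, so the transvections $t_v$, $v\in V$, generate an abelian group~$Z$. Extend $u_1,\dots,u_j$ to a basis of~$V$. The basis vectors and their pairwise sums are classes of curves disjoint from~$\sigma$, and their transvections generate~$Z$. So the preimage $\tG$ of~$Z$ in~$\Gamma_\sigma$ maps onto~$Z$.

Let $\CO$ be the localization of~$\F Z$ at a prime ideal disjoint from~$\CS_\sigma^+$. Then $H_q(\tG;\CO)=H_q(\I_\sigma)\otimes_{\F Z}\CO$, and it suffices to show that this vanishes for $q\le h$.

Let $Q(v)$ be the image of~$t_v$ in the multiplicative group of the residue field of~$\CO$, tensored with~$\Q$ and written additively. Then $Q$ is a quadratic map on~$V$. Let $b(v,w)=Q(v+w)-Q(v)-Q(w)$ be its polarization. By the choice of the prime ideal,
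$$
Q(x)\ne0,\qquad b(x,u_i)\ne0\quad\text{for all }i.
$$
Call a curve disjoint from~$\sigma$ \textit{active} if its class~$v$ lies in~$V$ and $Q(v)\ne0$. Then $t_v-1$ is a unit of~$\CO$. So any subgroup of~$\tG$ that contains the twist about an active curve as a central element has zero homology with coefficients in~$\CO$. In particular, we may assume that $Q(u_i)=0$ for all~$i$. We consider two cases.

\smallskip
\textsl{Case 1: $Q$ does not vanish on~$W$.} After renumbering, $b(u_1,u_2)\ne0$. Let $D_+$ consist of one hole from each of these two curves, and let $D_-$ consist of all other holes of~$S$. Every vertex of $Y(S)$ has class $\pm u_1\pm u_2$ and is active. Hence $H_*^{\tG}(Y(S);\CO)=0$. Since $\alpha(Y(S))\ge h+1$ by Proposition~\ref{prop_split}, the assertion follows from~\eqref{eq_pair}.

\smallskip
\textsl{Case 2: $Q$ vanishes on~$W$.} Then $x\notin W$, so $h\ge1$ and $V=W\oplus\Z v$ for some~$v$. We have $b(v,u_i)\ne0$ for all~$i$. The image $\bar v$ of~$v$ in $H_1(\oS;\Z)$ is primitive. Let $X$ be the complex of curves in~$S$ with classes in $\pm v+W$. Capping gives a homotopy equivalence $X\to\CC_{\bar v}(\oS)$. So $X$ is contractible if $h=1$. If $h\ge2$, then $\alpha(X)\ge h-1$, and Lemma~\ref{lem_push} applies. In both cases $H_q^{\tG}(\pt,X;\CO)=0$ for $q\le h$. It remains to prove that
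\begin{equation}\label{eq_X}
H_q^{\tG}(X;\CO)=0\qquad\text{for }q\le h.
\end{equation}

If $j=1$, then $Q(x)$ and $b(x,u_1)$ are linearly independent over~$\Q$, by the definition of~$\CS_\sigma^+$. Each vertex of~$X$ has a class proportional to $x+su_1$ with $s\in\Q$, and $Q(x+su_1)=Q(x)+s\,b(x,u_1)\ne0$. So all vertices are active, and \eqref{eq_X} holds. From now on let $j\ge2$.

A simplex of~$X$ cuts~$S$ into cyclically arranged blocks of total genus $h-1$. Call a block \textit{occupied} if it contains a hole of~$S$, and \textit{empty} otherwise. Empty blocks have positive genus. The \textit{core} of a simplex is the set of its curves adjacent to an occupied block. Removing a curve outside the core leaves the core unchanged. Removing a curve of the core strictly decreases the sum of the number of core curves and the total genus of the empty blocks. Filter the chains of~$X$ by this sum.

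Let $\kappa$ be a core with $a\ge1$ occupied blocks and $e$ empty ones, so that $|\kappa|=a+e$. Its stabilizer $\tG_\kappa$ fixes each of its curves and blocks. Let $Y_0$ be the join of the splitting complexes of the empty blocks, each of which has two holes. The contribution of~$\kappa$ to $H_q^{\tG}(X;\CO)$ is
\begin{equation}\label{eq_core}
H^{\tG_\kappa}_{q-a-e+1}(\pt,Y_0;\CO).
\end{equation}
It vanishes if $\kappa$ contains an active curve, since the twist about that curve is central and acts trivially on~$Y_0$. So assume that $\kappa$ contains none.

Orient holes as boundary components. We have $Q(v+w)=Q(v)+b(v,w)$ for $w\in W$. Hence the values $b(v,[y])$, over the holes~$y$ of~$S$ in an occupied block, sum to zero. They are all nonzero, so the block contains at least two such holes. In each occupied block, let $D_+$ consist of one hole~$c$ coming from~$\kappa$ and one hole~$y$ of~$S$, and let $D_-$ consist of the other holes. The corresponding splitting curves are active, since $Q([c]+[y])=\pm b(v,[y])$.

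Let $Y_1$ be the join of these splitting complexes. Replacing $Y_0$ with $Y_0*Y_1$ does not change~\eqref{eq_core}, since the stabilizer of every new simplex fixes an active curve. By Proposition~\ref{prop_split},
$$
\alpha(Y_0*Y_1)\ge(h-1)+a-e.
$$
So \eqref{eq_core} vanishes for $q<h+2a-2$. This suffices when $a\ge2$.

If $a=1$, we need one more degree. The occupied block now contains all holes of~$S$. Let $y$ be a hole of the first curve of~$\sigma$. The two holes of the second curve have opposite classes, so one of them, $z$, satisfies $b(v,[y]+[z])\ne0$. Redefine $Y_1$ as the complex of curves in the block that separate $\{c,y\}$ from all its other holes except~$z$. The hole $z$ may lie on either side. All these curves are active. By Fact~\ref{fact_cap}, $Y_1$ is homotopy equivalent to the splitting complex of the block with $z$ capped, and there we still have $|D_\pm|\ge2$. So the bound on $\alpha(Y_0*Y_1)$ remains valid.

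For $q=h$, the group~\eqref{eq_core} is thus the group of coinvariants of $\sH_{h-e}(Y_0*Y_1)\otimes\CO$. Consider a curve bounding a pair of pants with $c$ and~$z$. It is active. The twist about it acts trivially on~$Y_0$, and also on the homology of~$Y_1$, because the curve becomes peripheral when $z$ is capped. So the coinvariants vanish. This proves~\eqref{eq_X}.
\end{proof}

\section{The coefficient module}\label{sec_module}

Put $K=\F(t)$ and $\Lambda=K\otimes_{\F[t^{\pm1}]}\F U$. The ring $\Lambda$ is flat over~$\F U$. It is also free over the $K$-subalgebra generated by the elements~$n_u$, where $u$ runs over any subgroup of~$x^\perp$. So injective $\Lambda$-modules are injective over all these rings.

\begin{propos}\label{prop_E}
Let $M$ be an $\F U$-module with $K\otimes_{\F[t^{\pm1}]}M\ne0$. Then there are an injective $\Lambda$-module~$E$ and an isotropic direct summand $B\ni x$ of~$H$ such that
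\begin{enumerate}
\item $\Hom_U(M,E)\ne0$;
\item for each $u\in x^\perp\setminus B$, all nonzero elements of $K[n_u^{\pm1}]$ are invertible on~$E$.
\end{enumerate}
\end{propos}

\begin{proof}
Choose a simple subquotient $E_0$ of the $\Lambda$-module $K\otimes M$, and let $E$ be its injective hull. Then (1) holds by injectivity.

Let $u\in x^\perp\setminus\Z x$. By~\eqref{eq_heis}, conjugation by an element of~$U$ multiplies $n_u$ by a power of~$t$. Hence the $K[n_u^{\pm1}]$-torsion of any $\Lambda$-module is a submodule. So $E_0$ is either torsion or torsion-free. In the second case $E$ is torsion-free, being an essential extension of~$E_0$. It is also divisible, being injective. Then all nonzero elements of $K[n_u^{\pm1}]$ are invertible on~$E$.

Suppose that $E_0$ is torsion for both $u$ and~$v$, and take a nonzero $s\in E_0$. The space $K[n_v^{\pm1}]K[n_u^{\pm1}]s$ is finite-dimensional over~$K$ and invariant under $n_u$ and~$n_v$. Their commutator acts on it as the scalar $t^{\pm2(u\cdot v)}$ and has determinant~$1$. Hence $u\cdot v=0$. We may therefore take for~$B$ the smallest direct summand containing $x$ and all $u$ for which $E_0$ is torsion.
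\end{proof}

Fix such $E$ and~$B$. The elements $n_u$ with $u\in B$ generate a commutative Noetherian $K$-algebra~$\Lambda_B$. For a simplex $\sigma$ of $\CN(\Sigma,x)$, let $E_\sigma$ be the localization of the $\Lambda_B$-module~$E$ at the elements $n_u^m-1$, where $m\ge1$ and $u$ runs over the classes of curves of~$\sigma$ that lie in~$B$. The group $U$ preserves~$B$, and conjugation by $n\in U$ takes $n_u$ to~$n_{n(u)}$. So the modules $E_\sigma$ form a $G$-equivariant coefficient system. By Proposition~\ref{prop_E}(2), the whole set $\CS_\sigma$ is invertible on~$E_\sigma$.

\begin{propos}\label{prop_exact}
The cochain complex
\begin{equation}\label{eq_cochain}
0\longrightarrow E\longrightarrow\prod_{|\sigma|=1}E_\sigma\longrightarrow\prod_{|\sigma|=2}E_\sigma\longrightarrow\cdots,
\end{equation}
in which $E$ has degree~$0$, is exact in degrees less than~$g$.
\end{propos}

\begin{proof}
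This statement does not involve the action of~$G$. As an injective $\Lambda_B$-module, $E$ is a direct sum of indecomposable injectives~$E_i$. Each has a prime ideal~$\mathfrak{p}_i$ whose elements act locally nilpotently on~$E_i$, while all other elements act invertibly. Let $R_i$ be the set of $u\in B$ such that $n_u$ is a root of unity modulo~$\mathfrak{p}_i$. It is a saturated subgroup of~$B$, and $x\notin R_i$ because $n_x=t^2$. The module $E_\sigma$ is the sum of those~$E_i$ for which no curve of~$\sigma$ has its class in~$R_i$.

Let $\mathfrak{R}$ be the set of all saturated subgroups of~$B$ not containing~$x$. It is closed in $\{0,1\}^B$, hence compact and totally disconnected. Let $\mathcal{A}$ be the ring of locally constant functions $\mathfrak{R}\to\F$. We let $f\in\mathcal{A}$ act on~$E_i$ as the scalar~$f(R_i)$. Let $e_\sigma\in\mathcal{A}$ be the characteristic function of the set of $R$ containing the class of no curve of~$\sigma$. Then $E_\sigma=e_\sigma E=\Hom_{\mathcal{A}}(e_\sigma\mathcal{A},E)$.

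Thus \eqref{eq_cochain} is obtained by applying $\Hom_{\mathcal{A}}(-,E)$ to the chain complex of projective $\mathcal{A}$-modules with terms $\bigoplus_{|\sigma|=j}e_\sigma\mathcal{A}$, $j\ge0$. The maximal ideals of~$\mathcal{A}$ correspond to the points $R\in\mathfrak{R}$. The localization of this chain complex at~$R$ is $\tC\bigl(\CN(\Sigma,x,R\otimes\Q)\bigr)$, which is exact in degrees less than~$g$ by Corollary~\ref{cor_conn}. So the complex of projectives is exact in those degrees. Being bounded below, it is split exact there, and the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm_lf}}\label{sec_lf}

Assume that the theorem fails for some $k\le g-1$. Apply Proposition~\ref{prop_E} to $M=H_k(\I)$. Since $E$ is injective over~$\F U$,
$$
H^k(G;E)=\Hom_U\bigl(H_k(\I),E\bigr)\ne0.
$$
Call a vertex of $\CN(\Sigma,x)$ \textit{exceptional} if its class lies in $B\setminus\{\pm x\}$. Let $G_\sigma$ be the stabilizer of a nonempty simplex~$\sigma$ in~$G$. We claim that
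\begin{equation}\label{eq_vanish}
H^q(G_\sigma;E_\sigma)=0\quad\text{for }q\le g-|\sigma|,\quad\text{unless $\sigma$ is an exceptional vertex.}
\end{equation}
Indeed, under this assumption $\CS_\sigma^+$ is invertible on~$E_\sigma$. The elements $t$ and~$n_{u_i}$ are central in the image of $G\cap\Gamma_\sigma$ in~$U$. So Proposition~\ref{prop_stab} and Lemma~\ref{lem_ext} give the vanishing for $G\cap\Gamma_\sigma$. This is a normal subgroup of~$G_\sigma$, so \eqref{eq_vanish} follows, also after twisting by the orientation character of~$\sigma$.

\smallskip
\textsl{Step 1: restriction to exceptional vertices is injective.} By Proposition~\ref{prop_exact}, the hypercohomology of~$G$ with coefficients in~\eqref{eq_cochain} vanishes in degree~$k$. In its spectral sequence, the column $j=0$ is $H^*(G;E)$. The $j$th column is the product of the groups $H^*(G_\sigma;E_\sigma)$ over the orbits of simplices with $j$ vertices. For $j\ge2$, the differential from $H^k(G;E)$ to the $j$th column lands in degree $k-j+1\le g-j$, so it is zero by~\eqref{eq_vanish}. Hence the first differential is injective on $H^k(G;E)$. By~\eqref{eq_vanish}, only exceptional vertices contribute to its target.

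\smallskip
\textsl{Step 2: curves with classes outside~$B$.} Put $\CF=\CF(\Sigma,x,B\otimes\Q)$ and $\CN=\CN(\Sigma,x,B\otimes\Q)$. For a simplex $\sigma$ of~$\CN$ we have $E_\sigma=E$, and \eqref{eq_vanish} applies. As $\dim\sigma=|\sigma|-1$, this gives $H^k_G(\CN;E)=0$. By Proposition~\ref{prop_conn}(b), the pair $(\CF,\CN)$ has no ordinary homology in degrees at most $g-1$. Therefore
\begin{equation}\label{eq_generic}
H^k_G(\CF;E)=0.
\end{equation}

\smallskip
\textsl{Step 3: restriction to an exceptional vertex is zero.} Let $\gamma$ be exceptional, with class~$u$. Let $S$ be its piece, of genus $h=g-1\ge2$. The image $\bar x$ of~$x$ in $H_1(\oS;\Z)$ is a nonzero multiple of a primitive class~$\bar v$. The image $\overline{B}$ of $B\otimes\Q$ is isotropic and contains~$\bar v$.

Let $\overline{\CW}$ be the subcomplex of $\CC_{\bar v}(\oS)\times\CF(\oS,\bar x,\overline{B})$ consisting of the products $\sigma\times\tau$ of disjoint multicurves. Consider its projection to the first factor. The fibre over an interior point of~$\sigma$ is the join of the complexes $\CF(S')$ over the pieces of~$\sigma$. These pieces have total genus $h-1$, they have $x'=0$, and the classes of their holes lie in~$\overline{B}$. So each fibre has $\alpha\ge h-1$, by capping and Proposition~\ref{prop_conn}(d). With Fact~\ref{fact_min} this gives $\alpha(\overline{\CW})\ge h-1$.

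Let $\CW$ be the preimage of~$\overline{\CW}$ in $\CC_{\bar v}(\oS)\times\CF(S)$, where $\CF(S)\subseteq\CF$ is formed with the inherited data. Since $u\in B$, Fact~\ref{fact_cap} shows that $\CW\to\overline{\CW}$ is a homology isomorphism. The groups $G_\gamma$ and~$\Pi$ act on~$\CW$, and $\Pi$ acts trivially on~$\overline{\CW}$. By Lemma~\ref{lem_push}, a power of $n_u-1$ annihilates $H_q^{\I_\gamma}(\pt,\CW)$ for $q\le h=g-1$. By Lemma~\ref{lem_ext}, $H^k_{G_\gamma}(\pt,\CW;E_\gamma)=0$.

The projection $\CW\to\CF$ is $G_\gamma$-equivariant, so we have a commutative diagram
$$
\begin{array}{ccc}
H^k(G;E)&\longrightarrow&H^k_G(\CF;E)\\
\big\downarrow&&\big\downarrow\\
H^k(G_\gamma;E_\gamma)&\longrightarrow&H^k_{G_\gamma}(\CW;E_\gamma).
\end{array}
$$
The lower arrow is injective by the vanishing just proved. The upper right group is zero by~\eqref{eq_generic}. Hence the left arrow is zero.

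\smallskip
Steps 1 and~3 give $H^k(G;E)=0$. This contradiction proves Theorem~\ref{thm_lf}.\qed

\section{Proofs of Theorem~\ref{thm_main} and Corollary~\ref{cor_main}}\label{sec_fg}

Put $\Gamma=\Sp(H)$. We need two results on this group. By Tavgen's theorem~\cite{Tav}, in the form of \cite[Section~5]{Gai26a}, there are $x_1,\dots,x_m\in H$ with $\Gamma=\langle t_{x_1}\rangle\cdots\langle t_{x_m}\rangle$. By \cite[Theorem~16.2]{BMS}, every finite-dimensional representation of~$\Gamma$ over~$\Q$ agrees with an algebraic representation on a subgroup of finite index. In particular, every finitely generated $\Z\Gamma$-submodule of such a representation is a finitely generated abelian group.

\begin{lem}\label{lem_module}
If the groups $H_i(\I;\Z)$ are finitely generated for all $i<k$, then $H_k(\I;\Z)$ is a finitely generated $\Z\Gamma$-module.
\end{lem}

\begin{proof}
The groups $\Mod(\Sigma)$ and~$\Gamma$ are of type $FP_\infty$. So $H_*(\I;\Z)$ is the homology of a complex of finitely generated free $\Z\Gamma$-modules. Also, every $\Gamma$-module that is finitely generated over~$\Z$ is of type $FP_\infty$. By induction on the degree, the modules of cycles of this complex are of type $FP_\infty$ in degrees at most~$k$.
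\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We use induction on $k\le g-1$. By Lemma~\ref{lem_module}, $M=H_k(\I;\Z)$ is a finitely generated $\Z\Gamma$-module. For each prime field~$\F$, the module $M\otimes\F$ embeds in $H_k(\I;\F)$. By Theorem~\ref{thm_lf}, the translates of a finite-dimensional subspace under any $\langle t_{x_i}\rangle$ span a finite-dimensional subspace. Applying this $m$ times to the span of a finite generating set, we see that $M\otimes\F$ is finite-dimensional.

Let $T$ be the torsion subgroup of~$M$. Then $M/T$ is a finitely generated $\Z\Gamma$-submodule of $M\otimes\Q$, so it is a free abelian group of finite rank. It is therefore finitely presented over~$\Z\Gamma$, and $T$ is finitely generated over~$\Z\Gamma$. Hence $T$ has finite exponent. As an abelian group $M\cong T\oplus M/T$, so $T/pT$ is finite for every prime~$p$. It follows that $T$ is finite, and $M$ is finitely generated.
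\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
The Torelli group of the once-punctured surface is an extension of~$\I$ by $\pi_1(\Sigma)$, and $\I$ acts trivially on $H_*(\Sigma;\Z)$. The Torelli group of the surface with one boundary component is a central extension of that group by~$\Z$. The first assertion follows from the two Hochschild--Serre spectral sequences. The second follows from Theorem~\ref{thm_main} and Lemma~\ref{lem_module}.
\end{proof}

\end{document}
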